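\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ent}{\mathsf H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Square-Root Cancellation in Weierstrass Crystals]{Square-Root Cancellation and Quantum Dispersion \\ in Weierstrass Crystals}
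\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a non-analytic Weierstrass function with analytic generator, integer lacunarity and H\"older exponent $\alpha<1$. We prove that the dispersive exponent of $W$ lies between $\frac1{2\alpha}-\frac12$ and $\frac1{2\alpha}$, with no largeness assumption on the lacunarity. The optimal value $\frac1{2\alpha}$ is attained for every generator after a local average in space, and for almost every generator without averaging. The main tool is an optimal bound on the overlaps of inverse branches, proved by entropy methods. We deduce that the local time of $W$ exists for every $\alpha<1$, and we prove the phase diagram for the spectrum of Weierstrass crystals conjectured by Leclerc, Sabri and Sahlsten.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results on dispersion}
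The norm $\|e^{-itH}\|_{\ell^1(\Z)\to\ell^\infty(\Z)}$ measures how quickly a localised wave packet flattens under the Schr\"odinger evolution. For periodic Schr\"odinger operators on $\Z$ it is $O(|t|^{-1/3})$ \cite{DFY}. Much more is possible for the \emph{long-range crystals} studied in \cite{KPST},
\[
(H_{\mathbf w}u)(n)=\sum_{k\in\Z}w_ku(n+k),\qquad w_k=w_{-k}\ge0,\quad \mathbf w\in\ell^1(\Z).
\]
Leclerc, Sabri and Sahlsten \cite{LSS} showed that the weights $w_{\pm\lambda^j}=2^{-j}$ give the decay $|t|^{-N}$ once the integer $\lambda$ exceeds a threshold $\lambda_N$. Their arguments place this threshold between $2^N$ and $2^{10^7N}$. A special case of our main result locates it within a factor of two.

\begin{theorem}\label{thm:crystal}
Let $\lambda\ge3$ be an integer, let $w_{\pm\lambda^j}=2^{-j}$ for $j\ge0$, and let $w_k=0$ otherwise. For every $\eps>0$,
\[
|t|^{-\frac12\log_2\lambda}\lesssim\|e^{-itH_{\mathbf w}}\|_{\ell^1(\Z)\to\ell^\infty(\Z)}\lesssim|t|^{-\frac12\log_2\lambda+\frac12+\eps},\qquad |t|\ge1.
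\]
In particular the bound $O(|t|^{-N})$ holds if $\lambda>2\cdot4^N$ and fails if $\lambda<4^N$.
\end{theorem}

\subsection{From crystals to a sharp \texorpdfstring{$C^\alpha$}{C-alpha} van der Corput lemma}
For a real-analytic $1$-periodic generator $\varphi:\R\to\R$, an integer $\lambda\ge2$ and $0<\mu<1$, put
\[
W(\theta)=\sum_{j\ge0}\mu^j\varphi(\lambda^j\theta),\qquad
\alpha=\frac{|\ln\mu|}{\ln\lambda},\qquad
F(t,n)=\int_0^1e^{itW(\theta)}e^{-2\pi in\theta}\,d\theta .
\]
If the weights $w_k$ are the Fourier coefficients of $W$, then $H_{\mathbf w}$ is unitarily equivalent to multiplication by $W$ on $L^2(\T)$, where $\T=\R/\Z$, and
\begin{equation}\label{e:floquet}
\|e^{-itH_{\mathbf w}}\|_{\ell^1\to\ell^\infty}=\sup_{n\in\Z}|F(t,n)|.
\end{equation}
The \emph{Weierstrass crystal} $w_{\pm\lambda^j}=\mu^j$ corresponds to $\varphi(\theta)=2\cos2\pi\theta$. Since $|F(-t,-n)|=|F(t,n)|$, we only consider $t>0$.

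Fast dispersion belongs to the rough regime $\lambda\mu>1$, in which $\alpha<1$ and $W$ is $\alpha$-H\"older. By \cite[Theorem 1.2]{LSS}, $\sup_n|F(t,n)|\lesssim t^{-c(\varphi)/\alpha}$ when $\varphi$ is non-constant and $\lambda$ is large, with $c(\varphi)\approx2\cdot10^{-7}$ for the cosine. For the other values of $\lambda$, that theorem gives an unspecified positive exponent. We obtain the optimal constant, which is $1/2$ for every $\varphi$, through a bound valid in the whole rough regime.

\begin{theorem}\label{thm:main}
Let $\varphi$ be real analytic and $1$-periodic, let $\lambda\ge2$ be an integer and let $1/\lambda<\mu<1$. Suppose that $W$ is not analytic. Then for every $\eps>0$ and all $t\ge1$:
\begin{itemize}
\item[(1)] $\displaystyle t^{-\frac1{2\alpha}}\lesssim\sup_{n\in\Z}|F(t,n)|\lesssim t^{-\frac1{2\alpha}+\frac12+\eps}$;
\item[(2)] $\displaystyle t^{-\frac1{2\alpha}}\lesssim\sup_{m\in\Z}\Big(\frac1t\sum_{|n-m|\le t}|F(t,n)|^2\Big)^{1/2}\lesssim t^{-\frac1{2\alpha}+\eps}$.
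\end{itemize}
\end{theorem}

At time $t$ the wave is spread over about $t^{1/\alpha}$ sites. Part (2) says that no window of length $t$ carries much more than its share of the mass.

The hypothesis on $W$ is necessary for (2), since for analytic $W$ a fixed proportion of the mass stays on $O(t)$ sites. It is also easy to check. If $\lambda\nmid k$, then $\widehat W(k\lambda^n)=\mu^n\sum_{i=0}^n\mu^{-i}\widehat\varphi(k\lambda^i)$, so $W$ is not analytic as soon as $\sum_{i\ge0}\mu^{-i}\widehat\varphi(k\lambda^i)\ne0$ for one such $k$. This covers the sine and the cosine for all parameters. For fixed $\mu$, it covers every non-constant $\varphi$ when $\lambda$ is large. Theorem~\ref{thm:crystal} is thus the case $\varphi=2\cos2\pi\theta$, $\mu=1/2$ of part (1).

For almost every generator we remove the remaining factor $t^{1/2}$.

\begin{theorem}\label{thm:typical}
Let $\lambda\ge2$ be an integer and $1/\lambda<\mu<1$. Let $\varphi_0$ be real analytic and $1$-periodic, let $c_k>0$ decay at least exponentially, and let $X_k$ be independent and uniform on $[0,1]$. Then, almost surely, the analytic generator $\varphi(\theta)=\varphi_0(\theta)+\sum_{k\ge1}c_kX_k\cos2\pi k\theta$ satisfies
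\begin{equation}\label{e:sharp}
\sup_{n\in\Z}|F(t,n)|=t^{-\frac1{2\alpha}+o(1)},\qquad t\to\infty .
\end{equation}
\end{theorem}

With $\varphi_0=2\cos2\pi\theta$ and small $c_k$, this gives crystals arbitrarily close to a given Weierstrass crystal whose dispersive exponent is exactly $1/(2\alpha)$.

Let us describe the origins of the method. The passage from $F$ to twisted transfer operators comes from \cite{LSS}. Tsujii \cite{Tsujii} and Faure \cite{Faure} bounded such operators by the square root of the proportion of inverse branches which overlap in frequency, and we adapt their idea to a changing time parameter. The main new step is to count these overlaps optimally, at every point and for every analytic generator (Lemma~\ref{lem:tree}). Transversality estimates of this kind were known for generic generators \cite{AGT,Tsujii}. The tree lemmas of \cite{LSS,LR} need no genericity but give small exponents, while the sharp results of \cite{RS,Ren} concern dimensions, and hence typical points. Like the latter papers, we use Hochman's inverse theorem \cite{Hochman} together with the Ren--Shen dichotomy. We have to apply it to an arbitrary ergodic measure; see \cite{JR} for a related result on self-similar sets.

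Theorem~\ref{thm:typical} uses Kahane's moment method \cite{Kahane}, combined with a new counting lemma. We also recall that specially constructed functions for which the right side of \eqref{e:floquet} decays rapidly go back to Malliavin's disproof of spectral synthesis \cite{Malliavin}.

\subsection{Implications on local time}
The \emph{local time} of $W$ is the density, if there is one, of the occupation measure $\nu=W_*(d\theta)$. The question of its existence goes back to Geman and Horowitz \cite{GH}. It was answered for prevalent generators in \cite{BKM}, and for each non-constant analytic generator and large $\lambda$ in \cite{LSS}. The occupation estimates in the recent paper \cite{Liu}, which allows real $\lambda$, give the dimension of the graph but not absolute continuity. Theorem~\ref{thm:main} settles the whole rough regime for integer $\lambda$.

\begin{corollary}\label{cor:local}
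Let $\varphi$ be non-constant, real analytic and $1$-periodic, let $\lambda\ge2$ be an integer and let $1/\lambda<\mu<1$. Then $W$ has a local time. If $W$ is not analytic and $\alpha<1/(2k+3)$, the local time is $C^k$.
\end{corollary}

\subsection{Spectrum}
The measure $\nu$ also determines the spectral type of $H_{\mathbf w}$. The following phase diagram was conjectured in \cite[\S\,1.6(e)]{LSS}.

\begin{theorem}\label{thm:phase}
Let $\lambda\ge2$ be an integer and $0<\mu<1$. The Weierstrass crystal has purely absolutely continuous spectrum if $\lambda\mu\neq1$, and purely singular continuous spectrum if $\lambda\mu=1$.
\end{theorem}

The absence of eigenvalues and the case $\lambda\mu<1$ are in \cite[\S\,1.5]{LSS}. The case $\lambda\mu>1$ follows from Corollary~\ref{cor:local}, and singularity at $\lambda\mu=1$ is Proposition~\ref{prop:critical}. Singular occupation measures were previously found for the sine with $\lambda=2$, $\mu=1/2$ \cite{Buc} and for the Takagi--van der Waerden functions \cite{Allaart}.

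\subsection{Prospects}
We expect \eqref{e:sharp} to hold for every $W$ as in Theorem~\ref{thm:main}. We do not prove this for any prescribed generator, the cosine included. By Theorem~\ref{thm:main}(2), what remains is to rule out concentration inside a window of length $t$. We also leave open whether the local time is continuous for $1/3\le\alpha<1$.

\subsection*{Organisation of the paper}
Section~\ref{sec:proof} contains the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:typical}, and Section~\ref{sec:limits} the lower bounds. Local times and the critical case are treated in Section~\ref{sec:local}. Implied constants may depend on $\varphi,\lambda,\mu,\eps$.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:typical}}\label{sec:proof}

Until \S\,\ref{sec:typical} we work under the hypotheses of Theorem~\ref{thm:main}. Put
\[
\gamma=(\lambda\mu)^{-1}=\mu^{1/\alpha-1}\in(0,1).
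\]
Multiplying $\varphi$ by a constant only rescales time, so we assume $\|\varphi'\|_\infty\sum_{j\ge1}\gamma^j=\frac12$.

\subsection{Transfer operators}
Let $\cA=\{0,\dots,\lambda-1\}$, let $g_a(\theta)=(a+\theta)/\lambda$ for $\theta\in\R$, and write $g_{a_1\dots a_j}=g_{a_j}\circ\dots\circ g_{a_1}$. For a finite or infinite word $\ba=a_1a_2\dots$ define the \emph{slope}
\[
\ell_\ba(\theta)=\sum_{j=1}^{|\ba|}\gamma^j\varphi'(g_{a_1\dots a_j}(\theta)).
\]
Then $|\ell_\ba|\le\frac12$ and $|\ell_\ba'|\le C$. For finite $\ba$,
\begin{equation}\label{e:concat}
\ell_{\ba\bb}=\ell_\ba+\gamma^{|\ba|}\,\ell_\bb\circ g_\ba .
\end{equation}
Write $W_q(\theta)=\sum_{j<q}\mu^j\varphi(\lambda^j\theta)$ and define the twisted transfer operator on $L^2(\T)$ by
\[
\cL_{t,q}v=\lambda^{-q}\sum_{\ba\in\cA^q}(e^{itW_q}v)\circ g_\ba .
\]
Let $s=\mu^qt$. The relation $W(\theta)=W_q(\theta)+\mu^qW(\lambda^q\theta)$ and a direct differentiation give
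\begin{equation}\label{e:transfer}
\int_0^1e^{itW}v\,d\theta=\int_0^1e^{isW}\cL_{t,q}v\,d\theta,
\qquad (tW_q\circ g_\ba)'=s\,\ell_\ba\quad(\ba\in\cA^q).
\end{equation}

We say that $v$ has \emph{bandwidth} $t$ if it is a linear combination of exponentials $e^{i\xi\theta}$ whose frequencies $\xi$ lie in some interval of radius $t$, with arbitrary centre. The quantity to be estimated is
\[
M(t)=\sup_{\xi\in\R}\Big(\sum_{|2\pi n-\xi|\le t}|F(t,n)|^2\Big)^{1/2}=\sup_v\Big|\int_0^1e^{itW}v\,d\theta\Big|\le1,
\]
where $v$ runs over the unit vectors of $L^2(\T)$ of bandwidth $t$.

\subsection{Dispersion and a sharp Dolgopyat estimate}
The number of overlapping branches is
\[
N_q=\max_{\theta\in[0,1],\,y\in\R}\#\big\{\ba\in\cA^q:\ |\ell_\ba(\theta)-y|\le\gamma^q/2\big\}.
\]

\begin{theorem}[Dolgopyat-type estimate]\label{thm:dolgopyat}
For each $q\geq1$ there is $t_q\ge1$ such that, for $t\ge t_q$ and every $v\in L^2(\T)$ of bandwidth $t$,
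\[
\|\cL_{t,q}v\|_2\le3(\lambda^{-q}N_q)^{1/2}\|v\|_2 .
\]
\end{theorem}

The pigeonhole principle gives $\lambda^{-q}N_q\gtrsim\gamma^q$. This is essentially an equality.

\begin{lemma}[Optimal tree lemma]\label{lem:tree}
We have $\lambda^{-q}N_q\le\gamma^qe^{o(q)}$ as $q\to\infty$.
\end{lemma}

We first deduce dispersion from these two statements.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Fix $0<\beta<\frac1{2\alpha}-\frac12$. By Lemma~\ref{lem:tree} we can fix $q$ with $6(\lambda^{-q}N_q)^{1/2}\le\frac12\mu^{q\beta}$. Let $t\ge t_q$, let $s=\mu^qt$, and let $v$ be a unit vector of bandwidth $t$.

We have $\|W_q'\|_\infty\le\gamma^{-q}/2$. For $|\xi|\ge t\gamma^{-q}$, the derivative of $tW_q(\theta)-\xi\theta$ therefore has modulus at least $|\xi|/2$, and each higher derivative is $O_q(|\xi|)$. Repeated integration by parts bounds the Fourier coefficient of $e^{itW_q}$ at such a frequency $\xi\in2\pi\Z$ by $O_q(|\xi|^{-\beta-1})$. Hence $e^{itW_q}=P+O_q(t^{-\beta})$ uniformly, where $P$ has bandwidth $t\gamma^{-q}$.

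The operator $\cL_{0,q}$ is a contraction of $L^2(\T)$, and it either annihilates an exponential or divides its frequency by $\lambda^q$. So $\cL_{t,q}v$ is within $O_q(t^{-\beta})$ in $L^2$ of $\cL_{0,q}(Pv)$, which has bandwidth $2t\gamma^{-q}\lambda^{-q}=2s$. Split the latter function into two orthogonal pieces of bandwidth $s$. By \eqref{e:transfer} and Theorem~\ref{thm:dolgopyat},
\[
M(t)\le6(\lambda^{-q}N_q)^{1/2}M(s)+C_qt^{-\beta},
\qquad\text{so}\qquad t^\beta M(t)\le\tfrac12s^\beta M(s)+C_q .
\]
As $t^\beta M(t)$ is bounded on $(0,t_q]$, it is bounded everywhere. Thus, for every $\eps>0$,
\begin{equation}\label{e:window}
M(t)^2\lesssim t^{1-1/\alpha+\eps},\qquad t\ge1 .
\end{equation}
This contains both upper bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dolgopyat}]
Put $s=\mu^qt$ and $\omega=t\lambda^{-q}=s\gamma^q$. The frequencies of all the functions $v\circ g_\ba$, $\ba\in\cA^q$, lie in one interval $[\xi_0-\omega,\xi_0+\omega]$. Choose a Schwartz function $\chi$ with $\|\chi\|_{L^2(\R)}=1$ and Fourier support in $[-1,1]$, and set $\chi_z(\theta)=\omega^{1/2}\chi(\omega(\theta-z))$. For every $1$-periodic $G\ge0$,
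\begin{equation}\label{e:average}
\int_0^1\!\!\int_\R|\chi_z(\theta)|^2G(\theta)\,d\theta\,dz=\int_0^1G(\theta)\,d\theta .
\end{equation}
In particular $\|\cL_{t,q}v\|_2$ is the norm of $\chi_z(\theta)\cL_{t,q}v(\theta)$ in $L^2([0,1]\times\R)$. From now on let $G=\lambda^{-q}\sum_\ba|v\circ g_\ba|^2$, which is $1$-periodic with integral $\|v\|_2^2$.

We replace each phase by its tangent at $z$. By \eqref{e:transfer} and Cauchy--Schwarz,
\[
\chi_z\cL_{t,q}v=\lambda^{-q}\sum_\ba f_{\ba,z}+O\big(s(\theta-z)^2|\chi_z|G^{1/2}\big),
\]
where
\[
f_{\ba,z}(\theta)=e^{itW_q(g_\ba(z))}e^{is\ell_\ba(z)(\theta-z)}\chi_z(\theta)v(g_\ba(\theta)).
\]
By the analogue of \eqref{e:average} for $x^2\chi(x)$, the error has norm $O(s\omega^{-2})\|v\|_2=O_q(t^{-1})\|v\|_2$.

The Fourier support of $f_{\ba,z}$ lies within $2s\gamma^q$ of $\xi_0+s\ell_\ba(z)$. Each frequency therefore belongs to at most $4N_q$ of these supports. By Plancherel and Cauchy--Schwarz,
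\[
\Big\|\lambda^{-q}\sum_\ba f_{\ba,z}\Big\|^2_{L^2(\R)}\le4\lambda^{-q}N_q\int_\R|\chi_z|^2G\,d\theta .
\]
Integrating in $z$ gives $\|\cL_{t,q}v\|_2\le\big(2(\lambda^{-q}N_q)^{1/2}+O_q(t^{-1})\big)\|v\|_2$, which suffices.
\end{proof}

\subsection{Proof of the tree lemma}
We turn the worst overlaps into an ergodic measure, and then show that the slopes have full dimension for this measure. Analyticity enters through the following lemma.

\begin{lemma}[Separation]\label{lem:sep}
There are $C,Q\ge1$ with the following property. If $\ba,\bb\in\cA^{\mathbb N}$ differ in one of their first $k$ letters and $r>0$, then $\{\theta\in[0,1]:|\ell_\ba(\theta)-\ell_\bb(\theta)|\le r\gamma^k\}$ is covered by $Q$ intervals of length $C\lambda^kr^{1/Q}$.
\end{lemma}

\begin{proof}
We use the dichotomy of Ren and Shen \cite[Main Theorem and Theorem A]{RS}: if $\varphi$ is analytic, $1/\lambda<\mu<1$ and $W$ is not analytic, then $\ell_\ba\not\equiv\ell_\bb$ for all distinct $\ba,\bb\in\cA^{\mathbb N}$.

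The functions $\Delta=\ell_\ba-\ell_\bb$ with $a_1\ne b_1$ thus form a compact family of non-zero holomorphic functions on a strip around $\R$. Given a member of the family, choose a rectangle around $[0,1]$ on whose boundary it does not vanish. All nearby members have the same number of zeros $\zeta_i$ in the rectangle. By the minimum principle they satisfy $|\Delta(\theta)|\ge c\prod_i|\theta-\zeta_i|$ there. By compactness we may take $c>0$ uniform over the family, and the number of zeros at most $Q$. Hence $\{\theta\in[0,1]:|\Delta(\theta)|\le r\}$ is covered by $Q$ intervals of length $Cr^{1/Q}$.

In general $\ba$ and $\bb$ have a maximal common prefix $\mathbf c$ of length $j<k$. By \eqref{e:concat}, $\ell_\ba-\ell_\bb=\gamma^j\Delta\circ g_{\mathbf c}$ with $\Delta$ in the family, and the lemma follows.
\end{proof}

On $\cA^\Z$, with shift $\sigma$, write $a_i^j=a_i\dots a_j$ and let $\cP_j$ be the $\sigma$-algebra generated by $(a_i)_{i\le j}$. Define the continuous functions
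\[
\theta_j=\sum_{i\ge0}a_{j-i}\lambda^{-i-1},\qquad Y_j=\ell_{a_{j+1}^\infty}(\theta_j),\qquad S_l=\ell_{a_1^l}(\theta_0).
\]
Then $\theta_j=g_{a_j}(\theta_{j-1})$, the variable $S_l$ is $\cP_l$-measurable, and
\begin{equation}\label{e:Y}
Y_0=S_l+\gamma^lY_l .
\end{equation}

In the rest of this subsection logarithms are in base $2$, and $\tau=\log(1/\gamma)$. We write $\Ent$ for Shannon entropy and $\mathsf I$ for mutual information. For a real random variable $Y$ put $\Ent(Y;r\mid\cG)=\Ent(\lfloor Y/r\rfloor\mid\cG)$, and define $\Ent(\eta;r)$ likewise for a probability measure $\eta$. We use freely that these quantities change by $O(1)$ when $r$ is replaced by a comparable number, when $Y$ is moved by $O(r)$, or when a $\cG$-measurable variable is added to $Y$.

\begin{lemma}[Variational principle]\label{lem:var}
There is an ergodic $\sigma$-invariant probability measure $\Prob$ on $\cA^\Z$ for which
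\[
f:=\Ent(a_1\mid\cP_0,Y_0)\ge\limsup_{q\to\infty}q^{-1}\log N_q .
\]
\end{lemma}

\begin{proof}
Choose $\theta,y$ attaining $N_q$. Define a random $\ba\in\cA^\Z$ as follows. The letters $a_i$, $i\le0$, are fixed so that $\theta_0=\theta$. The word $a_1^q$ is uniform among the $N_q$ words counted, and $a_i=0$ for $i>q$. For $0\le j<q$ put $y_j=\gamma^{-j}(y-S_j)$. This is a function of $a_1^j$, and $|y_j-Y_j|\le\gamma^{q-j}$ by \eqref{e:Y}.

Let $J$ be uniform on $\{0,\dots,q-1\}$ and independent of $\ba$. Let $\Prob_q$ be the law of $(\sigma^J\ba,y_J)$ on $\cA^\Z\times[-2,2]$, and denote the last coordinate by $\tilde y$. Conditioning also on $J$ can only decrease entropy, so
\[
\Ent_{\Prob_q}(a_1\mid\cP_0,\tilde y)\ge\frac1q\sum_{j=0}^{q-1}\Ent(a_{j+1}\mid a_1^j)=\frac{\log N_q}q .
\]
Take a weak limit along a sequence realising the upper limit. Its marginal on $\cA^\Z$ is invariant. Moreover $\tilde y=Y_0$ almost surely, because $\int|\tilde y-Y_0|\,d\Prob_q=O(1/q)$.

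The conditional entropy above is the infimum of $-\int\log p(a_1\mid(a_i)_{i\le0},\tilde y)\,d\Prob_q$ over continuous positive probability kernels $p$. It is therefore upper semicontinuous in the measure, and the limit satisfies the required inequality. Finally, invariant sets belong to $\cP_0$ up to null sets. So $\Ent(a_1\mid\cP_0,Y_0)$ is the average of the same quantity over the ergodic components, and one of them will do.
\end{proof}

Fix this measure, and let $h=\Ent(a_1\mid\cP_0)\in[f,\log\lambda]$ be its entropy. Given $\cP_j$, the variables $Y_0$ and $Y_j$ determine each other. The chain rule therefore gives
\begin{equation}\label{e:folding}
\Ent(a_1^k\mid\cP_0,Y_0)=kf .
\end{equation}
Let $\eta_l$ be the conditional law of $Y_l$ given $\cP_l$, a random measure on $[-\frac12,\frac12]$. Put $e_n=\Ent(Y_0;\gamma^n\mid\cP_0)=\E\,\Ent(\eta_0;\gamma^n)$. For a probability measure $\eta$ of bounded support let
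\[
u_{i,m}(\eta)=\tfrac1m\big(\Ent(\eta;2^{-i-m})-\Ent(\eta;2^{-i})\big)\in[0,1].
\]

\begin{lemma}[Uniformity across scales]\label{lem:uniform}
There is $d\in[0,1]$ such that $e_n/n\to d\tau$ and
\begin{equation}\label{e:uniform}
\lim_{m\to\infty}\limsup_{N\to\infty}\frac1N\sum_{i=1}^N\E\,|u_{i,m}(\eta_0)-d|=0 .
\end{equation}
Moreover $f\le\log\lambda-d\tau$.
\end{lemma}

\begin{proof}
Let $Z_n=\Ent(\eta_0;\gamma^n)$. By \eqref{e:Y}, $\eta_0$ is the conditional average, given $\cP_0$, of the images of $\eta_l$ under $y\mapsto S_l+\gamma^ly$. The conditional entropy of one dyadic partition given another is concave in the measure. Hence
\begin{equation}\label{e:super}
Z_{l+n}-Z_l\ge\E[Z_n\circ\sigma^l\mid\cP_0]-O(1).
\end{equation}
Taking expectations, $e_n$ is superadditive up to a constant. So $e_n/n\to d\tau$ for some $d$, and $0\le d\le1$ because $Y_0$ is bounded. Summing \eqref{e:super} over $0\le l<N$ gives
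\[
\frac{Z_N}N\ge\frac1n\,\E\Big[\frac1N\sum_{l<N}Z_n\circ\sigma^l\,\Big|\,\cP_0\Big]-O\Big(\frac1n+\frac nN\Big).
\]
By the ergodic theorem, the first term on the right tends to $e_n/n$ in $L^1$. As $n$ is arbitrary, $\E(d\tau-Z_N/N)^+\to0$.

Now apply \eqref{e:super} with $\gamma^l\asymp2^{-i}$ and $\gamma^n\asymp2^{-m}$. By Jensen's inequality, $\E(d-u_{i,m}(\eta_0))^+\to0$ as $m\to\infty$, uniformly in $i$. For each fixed $m$, telescoping gives $N^{-1}\sum_{i\le N}\E\,u_{i,m}(\eta_0)\to d$. These two facts prove \eqref{e:uniform}.

Finally $\Ent(Y_0;\gamma^n\mid\cP_n)=O(1)$, so by \eqref{e:folding}
\[
e_n\le\mathsf I(a_1^n;Y_0\mid\cP_0)+O(1)=n(h-f)+O(1).
\]
Hence $f\le h-d\tau\le\log\lambda-d\tau$.
\end{proof}

We use the inverse theorem in the following form. It follows from \cite[Theorem 2.7]{Hochman}, since $u_{i,m}$ is the mean normalised entropy of the level-$i$ components considered there.

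\begin{theorem}[Hochman]\label{thm:hochman}
For every $\eps>0$ and every large $m$ there is $\delta>0$ such that the following holds for all large $N$. If $\eta,\vartheta$ are probability measures on $[0,1]$ and
\[
\Ent(\vartheta*\eta;2^{-N})<\Ent(\eta;2^{-N})+\delta N,
\]
then all but at most $\eps N$ of the indices $1\le i\le N$ satisfy $u_{i,m}(\eta)>1-\eps$ or $u_{i,m}(\vartheta)<\eps$.
\end{theorem}

The measure $\eta_0$ is not a convolution, because $\eta_l$ depends on the letters which determine $S_l$. We recover a convolution by revealing the recent letters and keeping an early block hidden.

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Since $N_q\gtrsim(\lambda\gamma)^q=\mu^{-q}$, we have $h\ge f>0$. By Lemmas~\ref{lem:var} and~\ref{lem:uniform}, it suffices to prove that $d=1$.

For $l>k\ge1$ write $\gamma^{-l}S_l=K_l+U_l$ with $K_l\in\Z$ and $U_l\in[0,1)$. Let $\cG_l\subset\cP_l$ be generated by $\cP_0$, $a_{k+1}^l$ and $K_l$. Let $\vartheta_l$ be the conditional law of $U_l$ given $\cG_l$, and put
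\[
D_l=\Ent(a_1^k\mid\cG_l).
\]
The dependence on $k$ is suppressed. Below, $O(1)$ terms do not depend on $k,l,n,L$.

\smallskip
\emph{Step 1: there is $C_1>1$ such that $D_l=o(k)$ as $k\to\infty$, uniformly in $l\ge C_1k$.}
Fix an integer $C_0$ with $C_0h>2\log\lambda$. Let $B_k$ be the event that some $\mathbf c\in\cA^k\setminus\{a_1^k\}$ satisfies
\[
|\ell_{\mathbf c\,a_{k+1}^\infty}(\theta_0)-\ell_{a_1^\infty}(\theta_0)|\le2\gamma^{C_1k}.
\]
Condition on $a_1^\infty$. If $C_1$ is large enough, Lemma~\ref{lem:sep} shows that $B_k$ confines $\theta_0$ to $Q\lambda^k$ intervals of length $\lambda^{-C_0k}$. It therefore confines the word $a_{1-C_0k}^0$ to a set of at most $3Q\lambda^k$ words. On the other hand, the chain rule for conditional probabilities and the ergodic theorem give
\[
-\tfrac1N\log\Prob(a_{1-N}^0\mid a_1^\infty)\longrightarrow\Ent(a_0\mid a_1^\infty)=h\qquad\text{almost surely}.
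\]
Consequently $\Prob(B_k)\le o(1)+3Q\lambda^k2^{-C_0kh/2}\to0$.

Suppose that $l\ge C_1k$, and that replacing $a_1^k$ by another word leaves $K_l$ unchanged. Then $B_k$ holds, by \eqref{e:concat}. So $a_1^k$ can be recovered from $\cG_l$ outside $B_k$, and Fano's inequality gives $D_l\le1+\Prob(B_k)\,k\log\lambda$.

\smallskip
\emph{Step 2: for each $n$ there is $L=L(n)$ such that, whenever $l\ge k+L$,}
\begin{align}
\E\,\Ent(\vartheta_l;\gamma^n)&\ge D_l-D_{l+n}-O(1),\label{e:lower}\\
\E\,\Ent(\vartheta_l*\eta_l;\gamma^n)&\le e_{l+n}-e_l+O(1).\label{e:upper}
\end{align}
Note that $a_{l-L+1}^l$ is $\cG_l$-measurable. Let $\bb=a_{l+1}^{l+n}$. As $\cG_{l+n}$ is contained in the $\sigma$-algebra generated by $\cG_l$, $\bb$ and $K_{l+n}$,
\[
D_l-D_{l+n}\le\mathsf I(a_1^k;\bb\mid\cG_l)+\Ent(K_{l+n}\mid\cG_l,\bb).
\]
The first term equals $\Ent(\bb\mid\cG_l)-\Ent(\bb\mid\cP_l)$. It is at most $\Ent(a_1^n\mid a_{1-L}^0)-\Ent(a_1^n\mid\cP_0)$, which is at most $1$ for large $L$. For the second term, \eqref{e:concat} gives
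\[
K_{l+n}=\big\lfloor\gamma^{-n}\big(K_l+U_l+\ell_\bb(\theta_l)\big)\big\rfloor .
\]
If $\lambda^{-L}\le\gamma^n$, then $\cG_l$ and $\bb$ determine $\ell_\bb(\theta_l)$ up to $O(\gamma^n)$. The second term is then at most $\Ent(U_l;\gamma^n\mid\cG_l)+O(1)$. This proves \eqref{e:lower}.

Next let $\bar Y_l=\gamma^n\lfloor\gamma^{-n}Y_l\rfloor$. Let $\bar\eta_l$ be its law given $\cP_l$, and $\bar\eta_l'$ its law given $a_{l-L+1}^l$. Their mean total variation distance $\eps_L$ does not depend on $l$, and $\eps_L\to0$ by martingale convergence. The law of $U_l+\bar Y_l$ given $\cG_l$ is $\E[\delta_{U_l}*\bar\eta_l\mid\cG_l]$, while $\E[\delta_{U_l}*\bar\eta_l'\mid\cG_l]=\vartheta_l*\bar\eta_l'$. So this law is at mean distance at most $2\eps_L$ from $\vartheta_l*\bar\eta_l$. Both measures live on $O(\gamma^{-n})$ cells of length $\gamma^n$. For $L$ large in terms of $n$, their mean entropies at scale $\gamma^n$ thus differ by at most $1$. Since $\gamma^{-l}Y_0=K_l+U_l+Y_l$, we get
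\[
\E\,\Ent(\vartheta_l*\eta_l;\gamma^n)\le\Ent(Y_0;\gamma^{l+n}\mid\cG_l)+O(1)\le\Ent(Y_0;\gamma^{l+n}\mid\cP_0,K_l)+O(1).
\]
As $K_l=\gamma^{-l}Y_0+O(1)$, this proves \eqref{e:upper}.

\smallskip
\emph{Step 3: conclusion.}
Fix $n$. Let $R=\lceil C_1k/n\rceil$, and choose $l$ uniformly from $\{k+L+in:0\le i<R\}$, independently of $\ba$. The averages of the right sides of \eqref{e:lower} and \eqref{e:upper} telescope. By Step 1, $D_{k+L+Rn}=o(k)$. By \eqref{e:folding}, and because $Y_0$ determines $K_{k+L}$ up to $O(1)$,
\[
D_{k+L}\ge kf-L\log\lambda-O(1).
\]
Also $(e_{k+L+Rn}-e_{k+L})/R\to nd\tau$ as $k\to\infty$. Taking $k$ large in terms of $n$, we obtain random measures $(\vartheta,\eta)=(\vartheta_l,\eta_l)$ such that $\eta$ is distributed as $\eta_0$ and
\[
\E\,\Ent(\vartheta;\gamma^n)\ge nf/C_1-O(1),\qquad \E\,\Ent(\vartheta*\eta;\gamma^n)\le nd\tau+O(1).
\]

Now let $n\to\infty$ and put $N=\lceil n\tau\rceil$. The difference $\Ent(\vartheta*\eta;2^{-N})-\Ent(\eta;2^{-N})$ is at least $-O(1)$ by concavity, and its mean is at most $nd\tau-e_n+O(1)=o(N)$. So the hypothesis of Theorem~\ref{thm:hochman} holds with probability tending to one. (Translating $\eta$ by $\frac12$ changes none of the entropies involved.)

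Suppose that $d<1$, and take $\eps<(1-d)/2$ and $m$ large. If $u_{i,m}(\eta)>1-\eps$, then $|u_{i,m}(\eta)-d|>(1-d)/2$. Since $\Ent(\vartheta;2^{-N})=\sum_{i=1}^Nu_{i,m}(\vartheta)+O(m)$, Theorem~\ref{thm:hochman} yields
\[
\frac f{C_1\tau}\le2\eps+\frac2{1-d}\limsup_{N\to\infty}\frac1N\sum_{i=1}^N\E\,|u_{i,m}(\eta_0)-d| .
\]
Let $m\to\infty$ and then $\eps\to0$. By \eqref{e:uniform} we get $f=0$, a contradiction.
\end{proof}

\subsection{Sharp dispersion for almost every generator}\label{sec:typical}
We now prove the upper bound in Theorem~\ref{thm:typical}, by estimating high moments of $F$. Fix an integer $p\ge1$. Let $\epsilon_i=1$ for $1\le i\le p$ and $\epsilon_i=-1$ for $p<i\le2p$. For $x\in[0,1)^{2p}$ and $1$-periodic $\psi$ put
\[
\Lambda_x(\psi)=\sum_{i=1}^{2p}\epsilon_i\sum_{j\ge0}\mu^j\psi(\lambda^jx_i),
\qquad
E_K(r)=\big\{x:\ |\Lambda_x(\cos2\pi k\,\cdot)|\le r\text{ for }1\le k\le K\big\}.
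\]
The near-diagonal points, where $|x_i-x_{i+p}|\lesssim r^{1/\alpha}$, contribute about $r^{p/\alpha}$ to the measure of $E_K(r)$. For large $K$ there is essentially nothing more.

\begin{lemma}[Counting lemma]\label{lem:count}
For all $p\geq1$ and $\eps>0$ there is $K$ such that $|E_K(r)|\lesssim_pr^{p/\alpha-\eps}$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $q$ be a large integer, $\delta=\lambda^{-q}$ and $K=\lambda^{3q}$. Constants in this proof depend only on $p,\lambda,\mu$ unless indicated. We claim that if $Kr\le\delta\mu^l$ and $\mathcal Q$ is a $\lambda$-adic cube of side $\lambda^{-l}$, then $E_K(r)$ meets at most $Cq^{2p}\lambda^{pq}$ of the $\lambda$-adic subcubes of $\mathcal Q$ of side $\lambda^{-l-q}$.

Fix a reference point $x'\in\mathcal Q\cap E_K(r)$. Given $x\in\mathcal Q\cap E_K(r)$ and an index $i$, put $u=\lambda^lx_i$ and
\[
\psi(\theta)=\cos^{2K}\pi(\theta-u)+\cos^{2K}\pi(\theta+u).
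\]
This is an even trigonometric polynomial of degree at most $K$, with $0\le\psi\le2$, $\psi(u)\ge1$ and $|\psi'|\le4\pi K$. At distance more than $\delta$ from $\pm u+\Z$ it is at most $2e^{-K\delta^2}=2e^{-\lambda^q}$. Since $\Lambda_x(1)=0$, we have $|\Lambda_x(\psi)|\le4Kr$, and likewise for $x'$. Hence
\begin{equation}\label{e:test}
\Big|\sum_{i'=1}^{2p}\epsilon_{i'}\sum_{j\ge-l}\mu^j\big(\psi(\lambda^{l+j}x_{i'})-\psi(\lambda^{l+j}x'_{i'})\big)\Big|\le8\delta .
\end{equation}
Choose a constant $J$ such that the terms with $j>J$ contribute at most $\frac14$, and such that $\gamma^J<\lambda^{-3}$. As $|x_{i'}-x'_{i'}|\le\lambda^{-l}$, the terms with $j<-Jq$ contribute $O(K\gamma^{Jq})$, which tends to $0$ as $q\to\infty$.

The value $\psi(\lambda^lx_i)\ge1$ occurs in \eqref{e:test} and must be cancelled. For large $q$, one of the points
\[
\lambda^{l+j}x_{i'}\ \text{ with }(i',j)\ne(i,0),\qquad\text{or}\qquad\lambda^{l+j}x'_{i'},\qquad\quad\max(-l,-Jq)\le j\le J,
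\]
therefore lies within $\delta$ of $\pm u+\Z$. Otherwise these points would contribute only $O(\mu^{-Jq}e^{-\lambda^q})$.

Write $x=x'+\lambda^{-l}z$ with $z\in[-1,1]^{2p}$. We have shown that for each $i$ there is a relation
\[
|z_i-b\,z_{i'}-c|\le\delta,\qquad b\in\{0\}\cup\{\pm\lambda^j:j\le J\},\quad(i',b)\ne(i,1).
\]
The triple $(i',b,c)$ belongs to a list of $O(q)$ triples which does not depend on $x$. There are thus $O(q^{2p})$ possible systems of relations.

Fix one system and consider the map $i\mapsto i'$ on $\{1,\dots,2p\}$. At a fixed point we have $|1-b|\ge\frac12$, so $z_i$ is determined up to $O(\delta)$. There are at most $p$ cycles of length at least two. Prescribe one coordinate on each of them up to $\delta$, which can be done in $O(\delta^{-p})$ ways. Every orbit ends in a cycle and $|b|\le\lambda^J$, so all coordinates are now determined up to $O(\delta)$. This proves the claim.

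Apply the claim for $l=0,q,\dots,(R-1)q$, with $R$ as large as allowed, so that $\mu^{Rq}\asymp_qr$. This gives $|E_K(r)|\le(Cq^{2p}\lambda^{-pq})^R$. Since $\lambda^{-1}=\mu^{1/\alpha}$, it remains to choose $q$ with $Cq^{2p}\le\mu^{-\eps q}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:typical}]
Take $K$ from Lemma~\ref{lem:count} with $\eps=1$. Choose an integrable $\kappa\ge\mathbf 1_{[0,1]}$ such that $\widehat\kappa(u)=\int\kappa(y)e^{iuy}dy$ vanishes for $|u|>1$. Condition on $(X_k)_{k>K}$ and bound the joint density of $X_1,\dots,X_K$ by $\prod_k\kappa(X_k)$. Expanding $|F|^{2p}$ and integrating first in these variables, we find
\[
\E|F(t,n)|^{2p}\le\int_{[0,1)^{2p}}\prod_{k=1}^K\big|\widehat\kappa\big(tc_k\Lambda_x(\cos2\pi k\,\cdot)\big)\big|\,dx
\le C_p\,|E_K(C_p/t)|\lesssim_pt^{1-p/\alpha},
\]
uniformly in $n$. Hence $|F(t,n)|>t^{-1/(2\alpha)+\eps}$ with probability $O_p(t^{1-2p\eps})$.

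The $C^\alpha$ norm of $W$ is bounded by a deterministic constant. So $|\partial_tF|\le C$, and $|F(t,n)|\le Ct|n|^{-\alpha}$ for $n\neq0$. For $t\in[T,2T]$ it therefore suffices to control $F$ for $|n|\le T^{(1+1/\alpha)/\alpha}$ and for $t$ in a grid of mesh $T^{-1/\alpha}$. The number of such pairs is bounded by a power of $T$ which does not depend on $p$. Take $p$ large and apply the Borel--Cantelli lemma along $T=2^j$. Then let $\eps\to0$ along a sequence.
\end{proof}

\section{Limits on the rate of dispersion}\label{sec:limits}

The lower bound in \cite[Proposition 3.2]{LSS} is $t^{-1/\alpha}$, and uses H\"older continuity at one point. Global H\"older continuity halves the exponent, by the classical argument behind Bernstein's theorem on absolutely convergent Fourier series.

\begin{proposition}\label{prop:lower}
If $\lambda\mu>1$, there is $C\geq1$ such that $\sum_{|n|\le Ct^{1/\alpha}}|F(t,n)|^2\ge\frac12$ for all $t\ge1$.
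\end{proposition}

\begin{proof}
By Parseval's identity,
\[
\sum_n|F(t,n)|^2|e^{2\pi inh}-1|^2=\|e^{itW(\cdot+h)}-e^{itW}\|_2^2\lesssim t^2|h|^{2\alpha}.
\]
For $|n|\ge K$, the mean of $|e^{2\pi inh}-1|^2$ over $0\le h\le1/K$ is at least $2-1/\pi$. Hence $\sum_{|n|\ge K}|F(t,n)|^2\lesssim t^2K^{-2\alpha}$. Take $K=Ct^{1/\alpha}$ with $C$ large and use $\sum_n|F(t,n)|^2=1$.
\end{proof}

The range $|n|\le Ct^{1/\alpha}$ contains $O(t^{1/\alpha})$ sites and is covered by $O(t^{1/\alpha-1})$ windows of length $t$. This gives the lower bounds, and completes the proofs of Theorems~\ref{thm:crystal}, \ref{thm:main} and~\ref{thm:typical}.

\section{Local time and spectral type}\label{sec:local}

\subsection{Absolute continuity in the rough regime}
For $\alpha$ near $1$, the decay in Theorem~\ref{thm:main}(1) is too slow to produce a density. We use the windowed bound \eqref{e:window} instead. It allows us to localise in $\theta$, and the localised measures have small support.

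\begin{proof}[Proof of Corollary~\ref{cor:local}]
If $W$ is analytic, it is non-constant and has finitely many critical points in $\T$, so $\nu$ is absolutely continuous. Suppose that $W$ is not analytic. We have $\widehat\nu(t)=\int e^{ity}d\nu(y)=F(t,0)$. If $\alpha<1/(2k+3)$, Theorem~\ref{thm:main}(1) shows that $(1+|t|)^k\widehat\nu(t)$ is integrable, so $\nu$ has a $C^k$ density.

Now let $\alpha<1$ be arbitrary. Take a Littlewood--Paley decomposition
\[
\nu=\zeta^0*\nu+\sum_{T=1,2,4,\dots}\zeta_T*\nu,\qquad\zeta_T(y)=T\zeta(Ty),
\]
where $\zeta^0,\zeta$ are Schwartz functions and $\widehat\zeta$ is supported in $\{1\le|t|\le4\}$. It suffices to show that $\sum_T\|\zeta_T*\nu\|_1<\infty$.

Fix $T$ and a smooth probability density $\rho$ supported in $[-1,1]$. Let $\nu_z$ be the image under $W$ of the measure $T\rho(T(\theta-z))\,d\theta$ on $\R$. Then
\[
\nu=\int_0^1\nu_z\,dz,\qquad\widehat{\nu_z}(t)=\sum_nF(t,n)\,\widehat\rho(2\pi n/T)\,e^{2\pi inz}.
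\]
For $T\le|t|\le4T$, Parseval's identity, the rapid decay of $\widehat\rho$ and \eqref{e:window} give
\[
\int_0^1|\widehat{\nu_z}(t)|^2dz\lesssim M(|t|)^2\lesssim T^{1-1/\alpha+\eps}.
\]
By Plancherel, $\int_0^1\|\zeta_T*\nu_z\|_2^2\,dz\lesssim T^{2-1/\alpha+\eps}$.

The probability measure $\nu_z$ is supported within $CT^{-\alpha}$ of $W(z)$. As $\alpha<1$, the integral of $|\zeta_T*\nu_z|$ over $|y-W(z)|>2CT^{-\alpha}$ is $O_A(T^{-A})$ for every $A$. Cauchy--Schwarz on the remaining interval yields
\[
\|\zeta_T*\nu\|_1\le\int_0^1\|\zeta_T*\nu_z\|_1\,dz\lesssim T^{-\frac\alpha2}\,T^{1-\frac1{2\alpha}+\eps}=T^{-\frac{(1-\alpha)^2}{2\alpha}+\eps}.
\]
For small $\eps$ this is summable over dyadic $T$.
\end{proof}

\subsection{Singularity in the critical regime}
The next result completes the proof of Theorem~\ref{thm:phase}.

\begin{proposition}\label{prop:critical}
Let $\varphi$ be even, real analytic and $1$-periodic, let $\lambda\mu=1$, and suppose that $W$ is not analytic. Then $\nu$ is singular.
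\end{proposition}

\begin{proof}
Suppose not. Then there are $K<\infty$ and a Borel set $A\subset[0,1]$ of positive measure such that $|A\cap W^{-1}(I)|\le K|I|$ for every interval $I$. Let $\cF$ be the class of continuous $V:\R\to\R$ with $|V^{-1}(I)|\le K|I|$ for every interval $I$. It is closed under locally uniform limits and under the \emph{zooms}
\[
V\longmapsto\lambda^n\big(V(r+\lambda^{-n}\,\cdot)-V(r)\big),\qquad r\in\R .
\]

\emph{Step 1: there is $G\in C^1(\R)$ with $W+G\in\cF$.}
We have $W_n'(\theta)=\sum_{j<n}\varphi'(\lambda^j\theta)$. The sets on which this tends to $+\infty$ and to $-\infty$ are disjoint, invariant under multiplication by $\lambda$, and exchanged by $\theta\mapsto-\theta$. By ergodicity both are null. The increments are bounded, so $(W_n'(\theta))_n$ has a bounded subsequence for almost every $\theta$. Choose such a point $\theta_*$ which is also a density point of $A$.

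The $n$-th zoom of $W$ at $r_n=\lambda^{-n}\lfloor\lambda^n\theta_*\rfloor$ has the form $W+G_n$, where
\[
G_n(0)=-W(0),\qquad G_n'(0)=W_n'(\theta_*)+O(1),\qquad\|G_n''\|_\infty\le\|\varphi''\|_\infty .
\]
Along a subsequence, $G_n\to G$ in $C^1_{\mathrm{loc}}$. The sets $\lambda^n(A-r_n)$ fill each bounded interval up to measure $o(1)$, so $W+G\in\cF$.

\smallskip
\emph{Step 2: all slopes occur.}
Since $\varphi'(0)=0$, the series
\[
V_0(u)=\sum_{j\in\Z}\lambda^{-j}\big(\varphi(\lambda^ju)-\varphi(0)\big)
\]
converges. It satisfies $V_0(\lambda u)=\lambda V_0(u)$, and $V_0-W$ is analytic with derivative $\Psi(u)=\sum_{j\ge1}\varphi'(\lambda^{-j}u)$. Put $V_b(u)=V_0(u)+bu$ and $\Sigma=\{b\in\R:V_b\in\cF\}$. The set $\Sigma$ is closed. It is non-empty, because the zooms of $W+G$ at $0$ converge to some $V_b$.

Let $r\in\Z[1/\lambda]$. In $V_0(r+u)-V_0(u)$ the terms with large $j$ cancel. So this function of $u$ is $C^1$, and its derivative at $0$ is $h(r)=\sum_{j\in\Z}\varphi'(\lambda^jr)$. The zooms of $V_b$ at $r$ therefore converge locally uniformly to $V_{b+h(r)}$. As $h(-r)=-h(r)$, we get $\Sigma+h(r)=\Sigma$.

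The translations preserving $\Sigma$ form a closed group. It contains $h(r+1)-h(r)=\Psi(r+1)-\Psi(r)$ for a dense set of $r$, and hence the whole range of the continuous function $\Psi(\cdot+1)-\Psi$.

Suppose that this function is constant. Since $\Psi(u)=O(\ln(2+|u|))$, the constant is zero. Then $\Psi$ is periodic and odd, so $V_0-W$ is periodic and $V_0$ is bounded. The scaling relation forces $V_0=0$, which makes $W$ analytic. This is excluded, so the group contains an interval and $\Sigma=\R$.

\smallskip
\emph{Step 3: a contradiction.}
Take $b=-V_0(1)$, so that $V_b\in\cF$ and $V_b(1)=0$. The $n$-th zoom of $V_b$ at $1$ is $u\mapsto V_b(\lambda^n+u)$, and these zooms converge uniformly on $[0,1]$. So $V_b$ is bounded on $\bigcup_n[\lambda^n,\lambda^n+1]$. This set has infinite measure, which contradicts $V_b\in\cF$.
\end{proof}

\end{document}
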